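# Limits of determinantal and cancellation-free formulas for Schubert polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the permanent is a specialization of a Schubert polynomial of polynomial size. Hence the Jacobi–Trudi identity has no polynomial-size extension to all Schubert polynomials unless VP = VNP. We show that the coefficients of Schubert polynomials in the basis of standard elementary monomials realize every GapP function exactly, and that the sign of a monomial coefficient of a quantum Schubert polynomial is #P-hard to compute. Neither expansion has a cancellation-free rule unless the polynomial hierarchy collapses. As a further consequence, counting the reduced words of a permutation is #P-complete.

## 1. Introduction

Let $e_j^{(k)}=e_j(x_1,\dots,x_k)$. The *standard elementary monomials* (SEMs) are the finite products $e_{\mathbf j}=\prod_k e^{(k)}_{j_k}$ with $0\le j_k\le k$. They form a basis of $\mathbb Z[x_1,x_2,\dots]$, so every Schubert polynomial has an expansion
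$$\mathfrak S_w=\sum_{\mathbf j}\alpha(w,\mathbf j)\,e_{\mathbf j}.$$
Fomin, Gelfand and Postnikov [FGP] obtain the quantum Schubert polynomial $\mathfrak S^q_w$ by replacing each $e_j^{(k)}$ here with $E_j^{(k)}$. These are defined by $E_0^{(0)}=1$, by $E_j^{(k)}=0$ unless $0\le j\le k$, and by
$$E_j^{(k)}=E_j^{(k-1)}+x_kE_{j-1}^{(k-1)}+q_{k-1}E_{j-2}^{(k-2)}.\tag{1}$$

We address three questions about these polynomials.

1. Does every Schubert polynomial have a determinantal formula?
2. Is there a cancellation-free rule for the SEM expansion?
3. Is there a cancellation-free rule for the monomial expansion of $\mathfrak S_w^q$?

### Previous results

Determinantal formulas for 2143-avoiding and 321-avoiding permutations are classical [Mac, BJS]. Determinants that give the SEM expansion were found for Schur polynomials by Kirillov and by Winkel [Win], and for 213-avoiding permutations by Postnikov and Stanley [PS]. Hatam, Johnson, Liu and Macaulay [HJLM] extended these to all permutations avoiding 13 patterns. Mukhopadhyay and Qiao [MQ] placed Schubert polynomials in VNP and left open whether they have polynomial-size circuits. A conditional lower bound for the weaker model of arithmetic formulas is known already for Schur polynomials [CKL].

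Question 2 is recorded as open in [Woo] and, in September 2026, in [Rod]. Signed formulas are known [PS]; see also [PR]. Winkel observed that the coefficients tend to be small, and they lie in $\{0,\pm1\}$ for $w\in S_6$ [Win, HJLM]. For Question 3, quantum bumpless pipe dreams [LOT] give a signed rule that has cancellation.

Monomial coefficients of $\mathfrak S_w$ are #P-complete when $w$ is given by its code in binary [ARY]. The recent preprint [X1] treats #P-hardness of Schubert structure constants for one-line input. Such results do not decide Questions 2 and 3, because a #P-hard quantity can have a cancellation-free rule. Pipe dreams are an example.

### New results

We answer all three questions negatively under standard complexity assumptions. Throughout, permutations are given in one-line notation, and indices and exponents in unary.

**Theorem 1.** For each $r\ge2$ there is a permutation $W$ of $r^{O(1)}$ letters such that the permanent of the generic matrix $(t_{ij})_{i,j\le r}$ is obtained from $\mathfrak S_W$ by replacing each variable with a complex constant or a constant multiple of some $t_{ij}$.

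By [V1, MQ], this family is VNP-complete under affine substitutions. So unless VP = VNP over $\mathbb C$, Schubert polynomials are not sums of polynomially many determinants of polynomial size whose entries have polynomial-size circuits. This covers elementary and complete symmetric polynomials as entries.

By a *cancellation-free rule* we mean a description of each coefficient as a signed count of objects that have polynomial size, are recognizable in polynomial time, and all have the same sign. Such a rule puts the absolute value of the coefficient in #P. This is the standard formalization [Pak, IPP]. Recall that GapP is the class of differences of two #P functions, and that PH is the polynomial hierarchy.

**Theorem 2.**

(a) The function $\alpha$ is in GapP. For every $f\in\mathrm{GapP}$ there is a polynomial-time map $I\mapsto(w,\mathbf j)$ with $\alpha(w,\mathbf j)=f(I)$.

(b) Deciding $\alpha=0$ is $\mathrm{C_=P}$-complete, and deciding $\alpha>0$ is PP-complete. If $|\alpha|\in\#\mathrm P$, then $\mathrm{PH}=\Sigma_2^p$.

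(c) The maximum of $|\alpha(w,\mathbf j)|$ over $w\in S_n$ and all $\mathbf j$ is $2^{\Theta(n^2)}$.

**Theorem 3.** Given $w$ and a monomial in $x$ and $q$, it is #P-hard to compute the sign ($+$, $-$ or $0$) of its coefficient in $\mathfrak S_w^q$. It is also #P-hard to approximate the absolute value within a factor of 2. If the absolute value is in #P, then PH collapses. All of this holds even for 321-avoiding $w$.

For 321-avoiding $w$, the polynomial $\mathfrak S_w^q$ is a single determinant [HJLM]. The obstruction in Theorem 3 is therefore different from that in Theorem 2.

**Theorem 4.** Counting the reduced words of a permutation is #P-complete. So is computing $\mathfrak S_w(1,1,\dots)$, the number of reduced pipe dreams.

Hardness in Theorems 3 and 4 is under polynomial-time Turing reductions. The enumeration of reduced words goes back to Stanley [Sta]. See [DP, CP] for related complexity questions, and [APP] for the computation of $\mathfrak S_w(1,1,\dots)$.

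The pipe dream statement is the one closest to [X1], whose full text was not available to me, and it may overlap with that work. The pattern-avoidance questions in [HJLM, §5] are not settled here.

## 2. SEM coefficients as divided differences

Let $w_0$ be the longest element of $S_n$ and let $\delta=(n-1,\dots,1,0)$. For $a\in\mathbb N^n$ write $|a|=\sum a_i$, $a!=\prod a_i!$ and $\Delta(a)=\prod_{i<j}(a_i-a_j)$. We use the following standard facts [Mac].

* **(S1)** $\partial_u\mathfrak S_v=\mathfrak S_{vu^{-1}}$ if $\ell(vu^{-1})=\ell(v)-\ell(u)$, and $\partial_u\mathfrak S_v=0$ otherwise. The same holds for double Schubert polynomials $\mathfrak S_v(y;z)$, with $\partial_u$ acting on $y$.
* **(S2)** $\mathfrak S_v(y;0)=\mathfrak S_v(y)$ and $\mathfrak S_v(0;-x)=\mathfrak S_{v^{-1}}(x)$. If the code $L$ of $v$ is weakly decreasing, then $\mathfrak S_v(y;-x)=\prod_j\prod_{i\le L_j}(y_j+x_i)$.
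* **(S3)** $\partial_{w_0}f=\Delta(x)^{-1}\sum_{\pi\in S_n}\operatorname{sgn}(\pi)\,\pi f$, and $\partial_{w_0}(g\,\partial_if)=\partial_{w_0}(f\,\partial_ig)$.

From (S1) and (S3), for $u\in S_n$,
$$\partial_{w_0}(x^\delta\,\partial_uf)=\partial_{w_0}(f\,\mathfrak S_{w_0u}).\tag{2}$$
For $|a|=\ell(u)$, define the integer $c(u,a)=\partial_ux^a$. Then (2) gives
$$c(u,a)=\partial_{w_0}(x^a\,\mathfrak S_{w_0u}).\tag{3}$$
If $|g|=\binom n2$, then
$$\partial_{w_0}x^g=\Delta(g)/g!.\tag{4}$$
Indeed, if $g$ is a rearrangement of $\delta$, both sides equal the sign of the rearrangement. Otherwise $g$ has a repeated entry and both sides vanish.

By (3) and (4), $c(u,a)$ is a signed count of some of the reduced pipe dreams of $w_0u$. These are subsets of a staircase with $\binom n2$ cells. Hence
$$c\in\mathrm{GapP},\qquad |c(u,a)|\le2^{\binom n2}.\tag{5}$$

The next lemma is a form of the duality in [PS, §17].

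**Lemma 5.** Let $u\in S_n$ and $L_1>\dots>L_n\ge0$. Let $v$ be the permutation with code $L$, and put $W=W(u,L)=uv^{-1}\in S_{L_1+1}$. Then $\mathfrak S_{W^{-1}}=\partial_ux^L$, and
$$\mathfrak S_W(x)=\Big(\partial_u^{\,y}\prod_{j=1}^n\prod_{i\le L_j}(y_j+x_i)\Big)\Big|_{y=0}
=\sum_{|a|=\ell(u)}c(u,a)\prod_{j=1}^ne^{(L_j)}_{L_j-a_j}.\tag{6}$$

*Proof.* We have $v(j)=L_j+1$ for $j\le n$. Thus $v$ is decreasing on $[n]$, and $\ell(vu^{-1})=\ell(v)-\ell(u)$. Apply (S1) and (S2), and expand in $y$. ∎

Since the $L_j$ are distinct, the nonzero products on the right of (6) are distinct SEMs. Two choices of $L$ will be useful.

* With $L=\delta$, we see that the SEM coefficients of $w\in S_n$ are values of $c(ww_0,\cdot)$, or zero. By (5), $\alpha\in\mathrm{GapP}$ and $|\alpha|\le 2^{\binom n2}$.
* With $L=(2n-1,\dots,n)$, we see that each $c(u,a)$ with all $a_j\le n$ is an explicit SEM coefficient of a permutation in $S_{2n}$.

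## 3. Graph polynomials inside Schubert polynomials

Consider a loopless directed multigraph on $[k]$ with no isolated vertices. Let its edges be $i_l\to j_l$ for $l=1,\dots,m$, with integer weights $D_l\ge1$. Put
$$G(z)=\prod_{l=1}^m\big(z_{i_l}^{D_l}-z_{j_l}^{D_l}\big).$$
This is a weighted version of the Alon–Tarsi graph polynomial.

Number the half-edges $1,\dots,2m$, listing those at vertex 1 first, then those at vertex 2, and so on. Half-edge $s$ has vertex $i(s)$ and belongs to edge $l(s)$. Fix $d\in\mathbb N^k$ with $\sigma:=|d|-\sum_l D_l\ge0$, and put
$$C=(2m+1)(|d|+1),\qquad n=C(k+m).$$
Write $1_S$ for the indicator vector of a set $S$.

**Lemma 6.** In time polynomial in $n$ one can construct $u\in S_n$ and $a\in\{0,\dots,n-1\}^n$, with $|a|=\ell(u)+\sigma$, such that the following hold.

(a) For every $S\subseteq[2m]$ of size $\sigma$,
$$c(u,a-1_S)=[z^d]\ G(z)\prod_{s\in S}z_{i(s)}.$$

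(b) We have $a_s\ge C$ for $s\le2m$, exactly one $s>2m$ has $a_s=0$, and $\mathfrak S_{w_0u}$ involves only $x_1,\dots,x_{2m}$.

*Proof.* The permutation will impose the constraints at the vertices. Antisymmetrization will impose those on the edges.

*The permutation.* Let $X_i=\{x_s:i(s)=i\}$, a block of consecutive variables. Put $\beta_s=C(k-i(s))$ for $s\le 2m$. Add $d_i+|X_i|-1$, which is less than $C$, to the first entry of $\beta$ in block $i$. The resulting sequence $\kappa$ is weakly decreasing and satisfies $\kappa_s+s\le n$. So $x^\kappa$ is the Schubert polynomial of a permutation in $S_n$.

In each block, apply the identity $\partial_{r-1}\cdots\partial_1x_1^{b+r-1}=h_b(x_1,\dots,x_r)$. These divided differences commute with multiplication by $x^\beta$. The result is nonzero, so (S1) gives an explicit $w\in S_n$ with
$$\mathfrak S_w=x^\beta\prod_{i=1}^kh_{d_i}(X_i).$$
Put $u=w_0w$.

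*The exponent.* Let $o_l=C(k+l-1)$ and $T=\bigcup_l\{o_l,\,o_l+D_l\}$. For $s\le2m$ put $a_s=o_{l(s)}-\beta_s$. Let $a_{2m+1},\dots,a_n$ list $\{0,\dots,n-1\}\setminus T$, in an order fixed below. Then (b) holds. Also $|a|+\ell(w)=\binom n2+\sigma$, so $|a|=\ell(u)+\sigma$.

*The coefficient.* The monomials of $x^{a-1_S}\mathfrak S_w$ all have coefficient 1. They are indexed by the vectors $b\in\mathbb N^{2m}$ whose sum on block $i$ is $d_i$. For $s\le 2m$, the exponent of $x_s$ is $o_{l(s)}+g_s$, where $g=b-1_S$ and $-1\le g_s\le|d|$.

By (3) and (4), a monomial contributes exactly when these $2m$ exponents fill $T$. Since $C>|d|+1$ and $D_l\le|d|$, this means that $g$ takes the values $0$ and $D_l$ on the two halves of each edge $l$.

So a contributing monomial amounts to giving each weight $D_l$ to one endpoint of its edge, in such a way that vertex $i$ receives $d_i-|\{s\in S:i(s)=i\}|$ in total. The same choices index the terms on the right of (a).

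It remains to compare signs. Every choice of endpoints, whether or not it satisfies the vertex constraints, defines a rearrangement of $\delta$. This rearrangement does not depend on $S$. Changing the choice on one edge transposes two entries and so reverses the sign, just as in $G$. There are at least two entries among $a_{2m+1},\dots,a_n$. Order them so that choosing $i_l$ for every $l$ has sign $+1$. Then all signs agree. ∎

## 4. Proof of Theorem 1

**Step 1: a graph for the permanent.** Take vertex variables $\rho_i$, $\gamma_j$ and $z_{ij}$ for $i,j\in[r]$. Apply Lemma 6 to
$$G=\prod_{i,j}(\rho_i-z_{ij})(z_{ij}^2-\gamma_j^2),\qquad
z^d=\prod_i\rho_i^{r-1}\prod_j\gamma_j^2\prod_{i,j}z_{ij}^2 .$$
Here $\sigma=r$ and $n=r^{O(1)}$. Put $\tau_s=t_{ij}$ for one half-edge $s$ at each vertex $z_{ij}$, and $\tau_s=0$ for all other half-edges. We have
$$[z^2]\,(1+tz)(\rho-z)(z^2-\gamma^2)=\rho+t\gamma^2.$$
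Therefore Lemma 6(a) gives
$$\sum_{|S|=r}c(u,a-1_S)\prod_{s\in S}\tau_s
=\Big[\prod_i\rho_i^{r-1}\prod_j\gamma_j^2\Big]\prod_{i,j}(\rho_i+t_{ij}\gamma_j^2)=\operatorname{per}(t).\tag{7}$$

**Step 2: the substitution.** In (6), the polynomials $\prod_{i\le L_j}(y+x_i)$ form a chain under divisibility. We construct a chain in which only the $j$th member depends on $\tau_j$ in the degrees that matter.

Let $N=r+1$. Define
$$R_j(y)=(y+\tau_j)\prod_{j<s\le2m}\big(y^N-(-\tau_s)^N\big)\quad(j\le2m),$$
and $R_j=1$ for $2m<j\le n+1$. Since $y^N-(-\tau)^N=\prod_{\zeta^N=1}(y+\zeta\tau)$, each quotient $R_j/R_{j+1}$ is a product of factors $y+\zeta\tau_s$. For $j\le2m$ we have $\deg R_j\le2mN$ and $a_j\ge C\ge(2m+1)N$. Hence
$$a_j-\deg R_j\ge N\qquad(j\le 2m).\tag{8}$$

For $j\le n$, put $U_j=1+y^{a_j-\deg R_j}$ if $a_j>0$, and $U_j=1$ if $a_j=0$. Put $U_{n+1}=1$. Each $U_j$ is an invertible power series.

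Let $M=\ell(u)+1$. Let $V_j$ be the monic polynomial of degree $M$ with $V_j\equiv U_j/U_{j+1}\pmod{y^M}$. Put $P_j=R_jV_jV_{j+1}\cdots V_n$ and $P_{n+1}=1$. Then
$$P_j\equiv U_jR_j\pmod{y^M}.$$
Over $\mathbb C$, each $P_j/P_{j+1}$ is a nonempty product of factors $y+\xi$, where $\xi$ is a constant or a constant multiple of a matrix entry.

Thus $L_j=\deg P_j$ is strictly decreasing, and $L_1=r^{O(1)}$. There is a substitution of the required kind under which $\prod_{i\le L_j}(y+x_i)$ becomes $P_j(y)$ for all $j$. Let $W=W(u,L)$. By (6), this substitution sends $\mathfrak S_W$ to $\partial_uF$, where $F$ is the part of $\prod_jU_j(y_j)R_j(y_j)$ of degree $\ell(u)$ in $y$.

**Step 3: evaluation.** Suppose $j>2m$ and $a_j>0$, so that $U_jR_j=1+y^{a_j}$. Consider a monomial of $F$ that uses the summand $1$ of this factor. By Lemma 6(b), its product with $\mathfrak S_{w_0u}(y)$ omits two variables, namely $y_j$ and the $y_s$ with $a_s=0$. By (3), $\partial_u$ kills this monomial. So for all $j>2m$ we may replace $U_jR_j$ by $y^{a_j}$.

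For $j\le2m$, (8) gives
$$U_jR_j=y^{a_j}+\tau_jy^{a_j-1}+(\text{terms of degree at most }a_j-N).$$
Since $|a|-\ell(u)=r<N$, the terms in parentheses cannot contribute in total degree $\ell(u)$. Hence $\partial_uF$ is the left side of (7). ∎

## 5. Proof of Theorem 2

**(a)** Membership in GapP was shown in §2. Let $f\in\mathrm{GapP}$. By the parsimonious Cook–Levin theorem, from an input $I$ we can compute a CNF formula $\varphi$, with at most three variables per clause, such that
$$f(I)=\sum_{\xi\text{ satisfying }\varphi}(-1)^{\xi_1}.$$
Here the bit $\xi_1$ selects one of the two #P functions whose difference is $f$.

Let $\Omega$ consist of the variables, the clauses, the pairs $(K,v)$ with variable $v$ occurring in clause $K$, and one further element $*$. Let $\mathcal A$ be the following indexed family of subsets of $\Omega$.

* For each variable $v$, take a "false" set $\{v\}$ and a "true" set consisting of $v$ and all pairs $(K,v)$. Add $*$ to the true set of the first variable.
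* For each clause $K$ and each assignment of its variables that satisfies it, take the set consisting of $K$ and the pairs $(K,v)$ with $v$ false.
* Take the set $\{*\}$.

Exact covers of $\Omega$ by members of $\mathcal A$ correspond bijectively to satisfying assignments. The number of sets in a cover is a constant minus $\xi_1$. Give each $A\in\mathcal A$ the weight $(-1)^{|A|-1}$, and give a cover the product of the weights of its sets. The total weight of the exact covers is then $\varepsilon f(I)$, for a known sign $\varepsilon$.

Introduce vertex variables $z_0$, $z_\omega$ for $\omega\in\Omega$, and $t_A$ for $A\in\mathcal A$. Put
$$G=\prod_{A\in\mathcal A}\Big(\big(z_0^{|A|}-t_A^{|A|}\big)\prod_{\omega\in A}(t_A-z_\omega)\Big).$$
The coefficient of $t_A^{|A|}$ in the factor indexed by $A$ is
$$z_0^{|A|}+(-1)^{|A|-1}\prod_{\omega\in A}z_\omega.$$
So the coefficient in $G$ of
$$z_0^{\sum_A|A|-|\Omega|}\prod_\omega z_\omega\prod_At_A^{|A|}$$
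is $\varepsilon f(I)$. If $\varepsilon=-1$, reverse one edge. Lemma 6, with $\sigma=0$, now gives $u$ and $a$ with $c(u,a)=f(I)$. By §2, this number is an explicit SEM coefficient.

**(b)** The classes $\mathrm{C_=P}$ and PP consist of the sets $\{f=0\}$ and $\{f>0\}$ with $f\in\mathrm{GapP}$. So completeness follows from (a).

For the collapse we argue as in [IPP]. If $|\alpha|\in\#\mathrm P$, then $\mathrm{C_=P}\subseteq\mathrm{coNP}$. Toda's theorem [Tod] states that $\mathrm{PH}\subseteq\mathrm P^{\#\mathrm P}$. The answers to #P queries can be guessed and then checked with a $\mathrm{C_=P}$ oracle. Hence $\mathrm{PH}\subseteq\mathrm{NP}^{\mathrm{C_=P}}\subseteq\Sigma_2^p$.

**(c)** The upper bound was shown in §2. For the lower bound we embed large Littlewood–Richardson coefficients.

Let $\mu\vdash N$ and $c^\lambda_{\mu\mu}>0$. Put $r=2\ell(\mu)$ and $n=r+2\mu_1$, where $\ell(\mu)$ is the number of parts. Note that $\ell(\lambda)\le r$ and $\lambda_1\le2\mu_1$. Take the Grassmannian $w\in S_n$ with $\mathfrak S_w=s_\mu(x_1,\dots,x_r)$.

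Write $\delta_r=(r-1,\dots,0)$. Let $a$ consist of $\mu+\delta_r$, followed by the elements of $\{0,\dots,n-1\}$ missing from $\lambda+\delta_r$. In (3), antisymmetrize in $x_1,\dots,x_r$ first. The bialternant formula then gives
$$c(w_0w,a)=\pm c^\lambda_{\mu\mu}.$$
This is an SEM coefficient of a permutation in $S_{2n}$.

We choose $\mu$ and $\lambda$ by a standard averaging argument (cf. [PPY]). Let $f^\mu$ count standard tableaux of shape $\mu$. A random permutation of $N$ letters has a monotone subsequence of length $l=\lceil3\sqrt N\rceil$ with probability at most $2\binom Nl/l!=o(1)$. There are $e^{O(\sqrt N)}$ partitions of $N$. So by RSK, some $\mu$ with $\mu_1,\ell(\mu)\le3\sqrt N$ has $(f^\mu)^2\ge N!\,e^{-O(\sqrt N)}$. Now
$$\sum_\lambda c^\lambda_{\mu\mu}f^\lambda=\binom{2N}N(f^\mu)^2,\qquad f^\lambda\le\sqrt{(2N)!}.$$
Hence some $c^\lambda_{\mu\mu}$ is at least $\binom{2N}{N}^{1/2}e^{-O(\sqrt N)}=2^{N-O(\sqrt N)}$. Since $n\le12\sqrt N$ and Schubert polynomials are stable under $S_n\subset S_{n+1}$, the lower bound follows. ∎

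## 6. Proof of Theorem 4

Let $\operatorname{red}(W)$ be the number of reduced words of $W$. Modulo a prime, both counts in Theorem 4 recover the signed number $c(u,a)$.

**Proposition 7.** Let $u\in S_n$ and $|a|=\ell(u)$, and let $p>\binom n2$ be prime. Then $L=a+p\delta$ is strictly decreasing, and $W=W(u,L)$ satisfies
$$\mathfrak S_W(1,1,\dots)\ \equiv\ \frac{(p\delta)!}{\ell(W)!}\operatorname{red}(W)\ \equiv\ c(u,a)\pmod p.$$
The middle term is a rational number whose denominator in lowest terms is prime to $p$.

For example, take $n=3$, $u=s_1$, $a=(0,1,0)$ and $p=5$. Then $c(u,a)=-1$ and $\mathfrak S_{W^{-1}}=s_{(9,6)}(x_1,x_2)$. The first two terms are $4$ and $2002/3003=2/3$. Both are $-1$ modulo 5.

*Proof.* The sequence $L$ is strictly decreasing because $0\le a_j<p$. By (6),
$$\mathfrak S_W(1,1,\dots)=\sum_{|b|=\ell(u)}c(u,b)\prod_j\binom{L_j}{b_j}.$$
Since $b_j<p$, we have $\binom{L_j}{b_j}\equiv\binom{a_j}{b_j}$. Since $|b|=|a|$, only $b=a$ survives. This proves the congruence for pipe dreams.

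For reduced words we use the Stanley symmetric function $F_v$. For all large $m$, the polynomial $F_v(x_1,\dots,x_m)$ is the image of $\mathfrak S_v$ under the operator $f\mapsto\partial_{w_0}(x^\delta f)$ of $S_m$. Its coefficient of $x_1\cdots x_{\ell(v)}$ is $\operatorname{red}(v)$ [Mac, Ch. VII; Sta].

By Jacobi–Trudi, this operator sends a monomial $x^b$ in $x_1,\dots,x_n$ to $\det(h_{b_i-i+j})_{i,j\le n}$. Returning to the staircase $\delta$ of length $n$, the coefficient of $x_1\cdots x_{|b|}$ in that determinant is
$$|b|!\,\det\Big(\frac1{(b_i-i+j)!}\Big)=|b|!\,\frac{\Delta(b+\delta)}{(b+\delta)!}.$$

Define a linear functional on $\mathbb Q[x_1,\dots,x_n]$ by $\Theta(x^g)=\Delta(g)/g!$. It is alternating, so $\Theta(f)$ depends only on $\partial_{w_0}f$. Apply the preceding formula to $\mathfrak S_{W^{-1}}=\partial_ux^L$. Using $\operatorname{red}(W)=\operatorname{red}(W^{-1})$ and then (2), we get
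$$\frac{\operatorname{red}(W)}{\ell(W)!}=\Theta(x^\delta\,\partial_ux^L)=\Theta\big(x^{p\delta}\cdot x^a\mathfrak S_{w_0u}\big).$$

Every monomial $x^g$ of $x^a\mathfrak S_{w_0u}$ has $|g|=\binom n2<p$. Therefore
$$(p\delta)!\;\Theta(x^{p\delta+g})=\frac{\Delta(p\delta+g)}{\prod_i\prod_{l=1}^{g_i}(p\delta_i+l)}\equiv\frac{\Delta(g)}{g!}\pmod p,$$
and both denominators are prime to $p$. Sum over the monomials and apply (4) and (3). ∎

Both counting problems are in #P. Given an oracle for either one, Proposition 7 computes $c(u,a)$ modulo each of the first $n^2$ primes exceeding $\binom n2$. These primes, and hence the sizes of the permutations $W$, are polynomial in $n$. By (5) and the Chinese remainder theorem, the residues determine $c(u,a)$. Computing $c$ is #P-hard by §5, so Theorem 4 follows. (This use of small primes follows [V2, BW].) ∎

## 7. Proof of Theorem 3

### 7.1. A hard counting problem

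Let $T(\lambda,\mu)=[x^\mu]e_\lambda$ be the number of 0/1 matrices with row sums $\lambda$ and column sums $\mu$.

**Proposition 8.** Computing $T(\lambda,\mu)$ from unary input is #P-hard under Turing reductions.

Unary hardness for contingency tables is already invoked in [X2], and I claim no priority for this proposition. Here is a self-contained proof of the version we need.

*Proof.* We reduce from counting the perfect matchings of a graph $\Gamma$ on $[n]$, with $n$ even. This problem is #P-hard [V2]. Put
$$b_i=6n^3+2ni^2+i,\qquad\lambda_i=b_i+1,\qquad D=|\lambda|,\qquad\mathcal E=\{b_i+b_j:ij\in\Gamma\}.$$
A sum $\sum_{i\in J}b_i$ lies in $\mathcal E$ only when $J$ is an edge. Indeed, $6n^3<b_i\le9n^3$ forces $|J|=2$. The sum $b_i+b_j$ then determines $i+j$ and $i^2+j^2$, and hence $\{i,j\}$.

Let $\mathcal U$ be the linear map that replaces each power $x_j^c$ in a monomial by $x_j(x_j-1)\cdots(x_j-c+1)$. For $|\mu|\ge D$, the multinomial theorem gives
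$$T\big((\lambda,1^{|\mu|-D}),\mu\big)=\frac{(|\mu|-D)!}{\mu!}\,(\mathcal Ue_\lambda)(\mu).\tag{9}$$

We express $\mathcal Ue_\lambda$ in the power sums $\mathsf p_m$. Fix $\tau\in S_D$ of cycle type $\rho$. Then $\mathsf p_\rho$ is the generating function for colorings of $[D]$ that are constant on the cycles of $\tau$. Apply the identity
$$x(x-1)\cdots(x-c+1)=\sum_{\pi\in S_c}\operatorname{sgn}(\pi)\,x^{\operatorname{cyc}(\pi)}$$
to each color class, where $\operatorname{cyc}$ counts cycles. Exchanging the sums gives
$$\mathcal U\mathsf p_\rho=\sum_{\pi\in S_D}\operatorname{sgn}(\pi)\prod_{O}\mathsf p_{\operatorname{cyc}(\pi|_O)},\tag{10}$$
where $O$ runs over the orbits of the group $\langle\pi,\tau\rangle$.

In the power-sum expansion of $e_\lambda$, the coefficient of $\mathsf p_\lambda$ is $(-1)^{D-n}/\prod_i\lambda_i$. Every other $\rho$ that occurs has more than $n$ parts. No denominator has a prime factor above $D$. By (10), we obtain $\mathcal Ue_\lambda=\Phi(\mathsf p_1,\dots,\mathsf p_D)$ for a polynomial $\Phi$ over $\mathbb Z[1/D!]$ that does not depend on the number of variables.

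Define $g(t)$ by substituting in $\Phi$
$$\mathsf p_m\mapsto t^{m-1}\ \text{ if }m-1\in\mathcal E,\qquad \mathsf p_m\mapsto0\ \text{ otherwise}.\tag{11}$$
On an orbit $O$, the cycles of $\pi$ and of $\tau$ are the vertices of a connected bipartite multigraph with edge set $O$. Hence
$$\operatorname{cyc}(\pi|_O)-1\le|O|-\operatorname{cyc}(\tau|_O).$$
It follows that $\deg g\le D-n$. A term of degree $D-n$ requires $\rho=\lambda$ and equality on every orbit.

In such a term, let an orbit $O$ consist of the cycles of $\tau$ indexed by $J\subseteq[n]$. Then $\operatorname{cyc}(\pi|_O)-1=\sum_{i\in J}b_i$ lies in $\mathcal E$, so $J$ is an edge $ij$. Also $\operatorname{cyc}(\pi|_O)=|O|-1$, so $\pi|_O$ is one of the $\lambda_i\lambda_j$ transpositions joining the two cycles. Consequently
$$[t^{D-n}]\,g=(-1)^{D-n/2}\cdot\#\{\text{perfect matchings of }\Gamma\}.$$

Finally, fix a prime $p>D$ and $t\in\{0,\dots,D\}$. The matrix $(k^m)_{1\le k,m\le D}$ is invertible modulo $p$. So we can find $M_1,\dots,M_D\in[p]$ such that, for each $m\le D$, the sum $\sum_kM_kk^m$ is congruent to the value prescribed in (11). Let $\mu$ have $M_k$ parts equal to $k$. Then $D\le|\mu|\le pD^2$, and one query (9) gives $g(t)$ modulo $p$.

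Interpolation now gives the number of perfect matchings modulo $p$. The first $n$ primes above $D$ have product greater than $n!$, so they determine this number. ∎

### 7.2. Operator words as quantum coefficients

On $\Lambda=\mathbb Z[e_1,e_2,\dots]$, with $e_0=1$ and $e_{-1}=0$, consider these operators:

* multiplication by some $e_j$, or by $h_2=e_1^2-e_2$;
* $H_k$, where $\sum_kt^kH_k$ is the ring homomorphism $e_j\mapsto e_j+te_{j-1}$;
* the derivation $\nabla$ with $\nabla e_j=e_{j-2}$.

The operator $H_k$ extracts the $k$th power of one added variable. Hence $T(\lambda,\mu)=H_{\mu_1}H_{\mu_2}\cdots e_\lambda$ when $|\lambda|=|\mu|$.

**Lemma 9.** Let $O_1,\dots,O_r$ be such operators, with all subscripts at most $K$, where $K\ge2$. Suppose $O_1\cdots O_r(1)$ is an integer. In time polynomial in $r$ and $K$, one can find a 321-avoiding $w$ and a monomial whose coefficient in $\mathfrak S_w^q$ is this integer.

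*Proof.* Put $k_i=(K+3)i$. Whenever $O_i$ is multiplication by some $g_i$, form $g_i(x_1,\dots,x_{k_i})$. We have
$$e_j^{(k)}=\mathfrak S_{s_{k-j+1}\cdots s_k},\qquad
h_2(x_1,\dots,x_k)=\mathfrak S_{s_{k+1}s_k}=e_1^{(k)}e_1^{(k+1)}-e_2^{(k+1)}.$$
The permutations that arise act on disjoint intervals. By the rule $\mathfrak S_{u\oplus v}=\mathfrak S_u\mathfrak S_{\mathrm{id}\oplus v}$ [HJLM, Prop. 2.4], the product of these polynomials is a Schubert polynomial $\mathfrak S_w$. Here $w$ is a product of distinct simple reflections, so it avoids 321.

Different factors use disjoint sets of superscripts, so multiplying out gives the SEM expansion. Therefore $\mathfrak S^q_w$ is obtained by replacing $e$ with $E$ in each factor.

Now set all variables to zero, except $x_{k_i}$ when $O_i$ is some $H_k$, and $q_{k_i-1}$ when $O_i=\nabla$. Let $\phi_i$ be the ring homomorphism $e_j\mapsto E_j^{(k_i)}$ under this specialization. By (1), $E_j^{(k)}$ is constant in $k$ for $k_i\le k<k_{i+1}$. The same recurrence gives the following, for every $f\in\Lambda$.

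* If $O_i=H_k$, then $[x_{k_i}^k]\,\phi_i(f)=\phi_{i-1}(H_kf)$.
* If $O_i=\nabla$, then $[q_{k_i-1}^1]\,\phi_i(f)=\phi_{i-1}(\nabla f)$.
* If $O_i$ is multiplication by $g_i$, then $\phi_i=\phi_{i-1}$, and the corresponding factor of $\mathfrak S^q_w$ becomes $\phi_i(g_i)$.

Extracting the indicated coefficients in the order $i=r,\dots,1$ gives $O_1\cdots O_r(1)$. ∎

### 7.3. Comparing two counts

Let $|\lambda|=|\mu|=D$, and suppose $\mu=(\nu,k)$ with $k\ge2$. Put
$$A=T(\lambda,(\nu,k)),\qquad B=T(\lambda,(\nu,k-1,1)).$$

**Lemma 10.** For integers $m,N\ge0$, the number $3^mB-NA$ is, up to a known sign, a monomial coefficient of $\mathfrak S^q_w$ for a 321-avoiding $w$. The instance can be constructed in time polynomial in $D$, $m$ and $\log(N+2)$.

*Proof.* Let $f=H_{\nu_1}H_{\nu_2}\cdots e_\lambda$. Then $H_kf=A$ and $H_{k-1}f=Be_1$, so
$$H_k(e_2f)=Ae_2+Be_1^2.$$
Write $(X,Y)$ for $g=Xe_2+Ye_1^2$. Direct calculation gives
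$$H_1(e_1g)=(X,\ X+3Y),\qquad\nabla(e_2g)=(2X,\ Y),\qquad\nabla(h_2g)=-(2X,\ Y-X),$$
and $H_2g=Y$.

Starting from $(A,B)$, apply the first operation $m$ times. This gives $(A,B')$ with $B'=3^mB+\frac{3^m-1}2A$.

Let $N'=N+\frac{3^m-1}2$. Read the binary digits of $N'$, starting with the least significant. Apply the second operation for each 0 and the third for each 1. By induction, after $i$ digits the state is
$$\pm\big(2^iA,\ B'-(N'\bmod2^i)A\big),$$
where the sign records the parity of the number of 1s read. After all digits, $H_2$ gives $\pm(B'-N'A)=\pm(3^mB-NA)$. Apply Lemma 9. ∎

### 7.4. Completion of the proof

We use a binary search of the kind familiar from [AA]. Suppose we have an oracle either for the sign of a coefficient or for its absolute value within a factor of 2. We show how to compute $T(\lambda,\mu)$.

By Lemma 9, one query decides whether $T(\lambda,\mu)=0$. Assume it is positive and that $\mu$ has a part $k\ge2$. In the notation of §7.3, $A>0$. Then $B>0$ too, since one can move a single 1 into a new column. Both numbers are at most $D!$.

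Choose the least $m$ with $3^m>20\,(D!)^2$, and put $\theta=3^mB/A$. We maintain integers $l\le\theta\le h$, starting from $l=0$ and $h=3^mD!$.

* With a sign oracle, Lemma 10 lets us bisect this interval.
* With an approximation oracle, query $A(\theta-l)$ and $A(h-\theta)$ using Lemma 10. If the first answer is at most the second, then $\theta-l\le4(h-\theta)$, so we may lower $h$ by $\lfloor(h-l)/5\rfloor$. Otherwise we may raise $l$ by the same amount.

After polynomially many steps, $h-l\le10$. We then know $B/A$ with error less than $1/(2(D!)^2)$. Its denominator is at most $D!$, so continued fractions recover it exactly.

Repeat this with $(\nu,k-1,1)$ in place of $\mu$. After fewer than $D$ rounds we reach $T(\lambda,1^D)=D!/\lambda!$. The product of the ratios found then determines $T(\lambda,\mu)$. By Proposition 8, both oracle problems are #P-hard.

Finally, Stockmeyer [Sto] proved that every #P function can be approximated within a factor of 2 in polynomial time with a $\Sigma_2^p$ oracle. If the absolute values of the coefficients were in #P, we would get $\mathrm{PH}\subseteq\mathrm P^{\#\mathrm P}\subseteq\mathrm P^{\Sigma_2^p}$, which is a collapse. ∎
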